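# Inversion of semilinear elliptic equations with power type nonlinearities on unknown manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $-\Delta_gu+q|u|^{r-1}u=0$ on a compact manifold of dimension $n\ge3$, where $r>0$ is not an odd integer. The manifold, the Lipschitz metric $g$ and the positive coefficient $q$ are all unknown. We prove that Dirichlet data on an arbitrary boundary patch, together with one averaged flux on a disjoint set, determine them up to an explicit gauge. When inputs and outputs share a patch, the gauge reduces to an isometry. For $r>1$ and $C^4$ metrics, we also prove Hölder stability from a finite-dimensional space of boundary values.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Superposition of powers and localized potentials. 4. Identification of the manifold and uniqueness. 5. Hölder stability with finitely many boundary profiles. Appendices A and B.

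## 1. Introduction

Lin [Lin22] recovered the coefficient of a fractional equation with a power type nonlinearity by combining an integral identity, localized potentials and a sign test. We use an integral identity of the same kind for a local equation whose geometry is unknown.

A *medium* is a triple $(M,g,q)$. Here $M$ is a compact connected smooth manifold of dimension $n\ge3$ with nonempty boundary, $g$ is a Lipschitz Riemannian metric, and $q\in L^\infty(M)$ is positive almost everywhere. Throughout the paper,
$$N(s)=|s|^{r-1}s,\qquad r\in(0,\infty)\setminus\{1,3,5,\dots\}.$$
The condition on $r$ says that $N$ is not a polynomial. It allows the Thomas–Fermi exponent $r=3/2$ and the quadratic law $|s|s$. The problem
$$-\Delta_gu+qN(u)=0\ \text{ in }M^\circ,\qquad u=f\ \text{ on }\partial M \tag{1.1}$$
has a unique solution $u_f$ for each $f\in C^\infty(\partial M)$. The Dirichlet-to-Neumann (DN) map is given by
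$$\langle\Lambda f,h\rangle=\int_{\partial M}h\,\partial_\nu u_f\,dS .$$
We call $h$ a *detector*. We ask whether $(M,g,q)$ can be recovered when $f$ and $h$ are supported in small disjoint parts of the boundary.

For integer powers, higher order linearization recovers $q$ on known manifolds of transversally anisotropic type [FO20, LLLS21a], and in Euclidean domains from partial data [KU20, LLLS21b]. In dimension two it also recovers the surface [LLLS21a]. Non-integer powers were treated in [LLST22], and measurements at one point in [ST23]. In both of these works the geometry is known.

The linear anisotropic Calderón problem was recently solved for smooth metrics with inputs and outputs on the same patch [OAI26]; see [Pre26] for its linearizations. Under those two hypotheses, the linear part of $\Lambda$ therefore determines $g$. Beyond them the linear problem has counterexamples. Daudé, Kamran and Nicoleau found non-uniqueness for disjoint data [DKN19], and for Hölder metrics with data on one patch [DKN20]. To our knowledge, the recovery of a general manifold from disjoint data for (1.1) was open for every exponent, even for smooth metrics.

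Our first result settles this problem for the exponents above, using a single detector. When we say that $\Gamma$ is an open subset of two boundaries, the two copies are identified by a smooth diffeomorphism.

**Theorem 1.1 (Disjoint data).** *Let $(M_j,g_j,q_j)$, $j=1,2$, be media of dimension $n$, and let $\Gamma$ be a nonempty open subset of both boundaries. Let $h_j\in C^\infty(\partial M_j)$ be nonnegative, not identically zero, and zero on $\Gamma$. Denote its harmonic extension by $w_j$. Then*
$$\langle\Lambda_1f,h_1\rangle=\langle\Lambda_2f,h_2\rangle\quad\text{for all }f\in C_c^\infty(\Gamma) \tag{1.2}$$
*if and only if there are a constant $\kappa>0$, a bi-Lipschitz homeomorphism $\Psi:M_1\to M_2$ and a positive $g_1$-harmonic function $c$ on $M_1^\circ$ with the following properties.*

*(i) $\Psi$ is a $C^1$ diffeomorphism of the interiors and $\Psi|_\Gamma=\mathrm{Id}$. The functions $c$ and $1/c$ are bounded, and $c$ tends to $1$ at every point of $\Gamma$.*

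*(ii) $\Psi^*g_2=(\kappa c^2)^{2/(n-2)}g_1$.*

*(iii) $\Psi^*(q_2\,dV_2)=\kappa c^{r+1}q_1\,dV_1$ and $w_1=\kappa c\,(w_2\circ\Psi)$.*

**Remark.**

(a) The gauge is the substitution $u_1=c\,(u_2\circ\Psi)$. For $\kappa=1$, (ii) is the conformal invariance observed for the linear problem in [DKN19].

(b) With one detector, the linear part of the data is the single function $\partial_\nu w|_\Gamma$. The manifold is recovered from the nonlinear part.

(c) If $r>1$, only arbitrarily small multiples of each $f$ are needed.

The second result removes the conformal factor when the two patches coincide. Its novelty lies in the regularity of the metrics.

**Theorem 1.2 (One patch).** *Let two media of dimension $n$ satisfy $\langle\Lambda_1f,h\rangle=\langle\Lambda_2f,h\rangle$ for all $f,h\in C_c^\infty(\Gamma)$. Then there is an isometry $\Psi:(M_1,g_1)\to(M_2,g_2)$ with $\Psi|_\Gamma=\mathrm{Id}$ and $q_2\circ\Psi=q_1$.*

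The last result concerns stability, which is at best logarithmic in the linear Calderón problem [Man01]. Fix $M$, a smooth metric $g_0$ and $E\ge1$. Let $\mathcal A_E$ be the set of pairs $(g,q)$ with
$$\|g\|_{C^4}\le E,\qquad g\ge g_0/E,\qquad \|q\|_{C^1}\le E,\qquad q\ge1/E .$$

**Theorem 1.3 (Hölder stability).** *Assume also that $r>1$. There are a finite-dimensional space $V\subset C^\infty(\partial M)$ and constants $C,\theta>0$, depending only on $M,g_0,E,r$, with the following property. Suppose that $(g_j,q_j)\in\mathcal A_E$, that $\varepsilon>0$, and that*
$$|\langle\Lambda_1f,h\rangle-\langle\Lambda_2f,h\rangle|\le\varepsilon\quad\text{for all }f,h\in V\text{ with }\|f\|_\infty,\|h\|_\infty\le1 .$$
*Then some $C^3$ diffeomorphism $\Psi$ of $M$ with $\Psi|_{\partial M}=\mathrm{Id}$ satisfies*
$$\|\Psi^*g_2-g_1\|_{C^0}+\|q_2\circ\Psi-q_1\|_{C^0}\le C\varepsilon^\theta .$$

Our starting point is the observation in [Lin22] that the first nonlinear term of the DN map integrates $q$ against a power of one linear solution times a second, positive one. Lin localizes the first solution and reads off supports from the sign of this integral, following [Geb08, HL19].

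A harmonic function cannot concentrate in the interior. However, superpositions of its shifted powers can, once several harmonic functions are combined. This is a form of the equimeasurability theorem of Plotkin [Plo74] and Rudin [Rud76], which has the same exceptional exponents. We use it to compare two measures in the target space of the Poisson embedding of Lassas, Liimatainen and Salo [LLS20]. The comparison shows that the two embedded manifolds coincide, a step that required real analyticity in [LLS20].

The proofs use no uniqueness theorem for the linear Calderón problem. They do not cover odd integer exponents, and in particular they say nothing about the linear or the cubic equation.

Section 2 derives the integral identity, and Section 3 contains the localization tools. Theorems 1.1 and 1.2 are proved in Section 4, and Theorem 1.3 in Section 5. The appendices state the standard elliptic results that we use.

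## 2. Preliminaries

### 2.1. Notation

We write $du\cdot dv$ for the inner product given by $g$, and $d(x)$ for the distance to $\partial M$. The notation $a\asymp b$ means $C^{-1}b\le a\le Cb$. A function is *harmonic* if it solves $\Delta_gv=0$ weakly. The harmonic extension of $f\in C^\infty(\partial M)$ is denoted by $v_f$, or by $v_{j,f}$ in the $j$th medium. It belongs to $W^{2,p}(M)\cap C^1(M)$ for all $p<\infty$.

A *coordinate ball* is a closed Euclidean ball in an interior chart, or a closed half-ball in a boundary chart.

If $c>0$ is harmonic, $y\in H^1_{\rm loc}(M^\circ)$, and $\varphi\in H^1$ has compact support in $M^\circ$, then
$$\int c^2\,dy\cdot d\varphi\,dV=\int d(cy)\cdot d(c\varphi)\,dV. \tag{2.1}$$
Indeed, the two integrands differ by $dc\cdot d(cy\varphi)$.

### 2.2. The Dirichlet problem

**Proposition 2.1 (Well-posedness).** *For $f\in C^\infty(\partial M)$, problem (1.1) has a unique solution in $H^1_{\rm loc}(M^\circ)\cap C(M)$. It lies in $W^{2,p}(M)$ for all $p<\infty$, and $|u_f|\le\|f\|_\infty$. The same is true when $q=0$.*

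*Proof.* Minimize the convex functional $\int\frac12|du|^2+\frac{1}{r+1}q|u|^{r+1}$ among $H^1$ functions with trace $f$. Truncation at $\pm\|f\|_\infty$ does not increase it, so there is a minimizer with the stated bound. This minimizer solves (1.1), and Proposition A.1 gives its regularity.

Let $u,u'$ be two solutions and let $\delta>0$. The function $(u-u'-\delta)_+$ has compact support in $M^\circ$. Testing the difference of the equations with it, and using that $N$ is increasing, shows that it vanishes. Hence $u\le u'$, and symmetry gives equality. ∎

Define
$$\ell(f,h)=\int_M dv_f\cdot dv_h\,dV,\qquad I(f,h)=\int_M q\,N(v_f)\,v_h\,dV .$$

**Proposition 2.2 (The integral identity).** *For $f,h\in C^\infty(\partial M)$,*
$$\langle\Lambda f,h\rangle=\ell(f,h)+\int_M qN(u_f)v_h\,dV. \tag{2.2}$$
*Moreover, if $t>0$ and $t^{r-1}\to0$, then*
$$t^{-1}\langle\Lambda(tf),h\rangle=\ell(f,h)+t^{r-1}\big(I(f,h)+o(1)\big). \tag{2.3}$$
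*If $r>1$ and $t,\|f\|_\infty,\|h\|_\infty\le1$, the term $o(1)$ is bounded by $Ct^{r-1}$, uniformly on $\mathcal A_E$.*

*Proof.* Green's formula and $\int d(u_f-v_f)\cdot dv_h\,dV=0$ give (2.2).

The function $u^t=u_{tf}/t$ satisfies $|u^t|\le\|f\|_\infty$ and
$$\Delta_g(u^t-v_f)=t^{r-1}qN(u^t),\qquad (u^t-v_f)|_{\partial M}=0 .$$
Thus $\|u^t-v_f\|_\infty\le Ct^{r-1}\|f\|_\infty^r$. Insert this in (2.2). The remaining claims follow because $N$ is continuous, and is locally Lipschitz when $r>1$. ∎

In particular, the values $\langle\Lambda(tf),h\rangle$ for $t>0$ determine both $\ell(f,h)$ and $I(f,h)$.

## 3. Superposition of powers and localized potentials

### 3.1. Superposition of powers

The following quantitative version of the Plotkin–Rudin argument is where we use that $N$ is not a polynomial.

**Lemma 3.1.** *Let $\rho$ be a signed measure supported in $[-R,R]$, with total variation at most $R$. Suppose that, for some $\varepsilon\ge0$,*
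$$\Big|\int N(s-t)\,d\rho(s)\Big|\le\varepsilon(1+|t|)^r\quad\text{for all }t\in\mathbb R .$$
*There are $k=k(r)$ and $C=C(r,R)$ such that, for $\tau\in\mathbb R$ and $0<\delta\le1$,*
$$\Big|\int e^{i\tau s}\,d\rho(s)\Big|\le C\delta+C\varepsilon\,\delta^{-k}(1+|\tau|)^k .$$
*In particular, $\varepsilon=0$ implies $\rho=0$.*

*Proof.* The tempered distribution $N$ is odd and homogeneous of degree $r$. Hence
$$\widehat N(\xi)=c_r\operatorname{sgn}(\xi)|\xi|^{-r-1}\quad\text{on }\mathbb R\setminus\{0\}.$$
If $c_r$ were zero, $\widehat N$ would be supported at the origin and $N$ would be a polynomial. So $c_r\neq0$.

Choose $\tau'$ with $|\tau'-\tau|\le2\delta$ and $|\tau'|\ge2\delta$. Choose a smooth $\beta\ge0$ supported in $[\tau'-\delta,\tau'+\delta]$, with integral one and $|\beta^{(j)}|\le C_j\delta^{-j-1}$. Define a Schwartz function $\psi$ by $\widehat\psi=2\pi\beta/\widehat N$. Then
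$$(N*\psi)(s)=\int e^{is\xi}\beta(\xi)\,d\xi ,$$
and this differs from $e^{i\tau s}$ by at most $3R\delta$ on $[-R,R]$. Fix an integer $j>r+1/2$. Fubini's theorem and the hypothesis give
$$\Big|\int N*\psi\,d\rho\Big|\le\varepsilon\int(1+|t|)^r|\psi(t)|\,dt\le C\varepsilon\|\widehat\psi\|_{H^j}\le C\varepsilon\,\delta^{-k}(1+|\tau|)^k .$$
The last step uses $\delta\le|\xi|\le|\tau|+3$ on $\operatorname{supp}\beta$. ∎

### 3.2. Localized potentials

**Theorem 3.2 (Runge approximation).** *Let $K$ be a union of one or two disjoint coordinate balls, and let $\Gamma_0\subset\partial M$ be open with $\Gamma_0\not\subset K$. Let $v$ be $C^1$ and harmonic in a neighborhood $U$ of $K$, with $v=0$ on $U\cap\partial M$. Then there are $f_i\in C_c^\infty(\Gamma_0\setminus K)$ such that $v_{f_i}\to v$ in $C^1$ on smaller concentric balls. If $g\in C^2$, the convergence holds in $C^2$.*

*Proof.* By Proposition A.1, it suffices to obtain convergence in $L^2(K)$. Let $F\in L^2(K)$ be orthogonal to every $v_f$ with $f\in C_c^\infty(\Gamma_0\setminus K)$. Extend $F$ by zero, and solve $-\Delta_gz=F$ with $z\in H^2\cap H_0^1$. Then
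$$0=\int Fv_f\,dV=-\int_{\partial M}f\,\partial_\nu z\,dS .$$
So $z$ has zero Cauchy data on $\Gamma_0\setminus K$. Since $M^\circ\setminus K$ is connected, unique continuation gives $z=0$ outside $K$. Consequently $\int Fv\,dV=\int dz\cdot dv\,dV=0$. The Hahn–Banach theorem completes the proof. ∎

**Corollary 3.3 (Prescribed jets).** *Let $x\in M^\circ$ and let $\Gamma_0\subset\partial M$ be nonempty and open. Every $1$-jet at $x$ is the jet of some $v_f$ with $f\in C_c^\infty(\Gamma_0)$. If $g\in C^2$, the same holds for every $2$-jet that satisfies the Laplace equation at $x$.*

*Proof.* In coordinates, let $P$ be a polynomial with the given jet. Solve $\Delta_gz=-\Delta_gP$ in the ball of radius $\delta$ about $x$, with zero boundary values. In the first case the right side is bounded. In the second it is Lipschitz and vanishes at $x$. The rescaled elliptic estimates give $\|z\|_{C^1}=O(\delta)$ and $\|z\|_{C^2}=O(\delta)$, respectively.

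Apply Theorem 3.2 to $P+z$. It shows that the attained jets form a dense linear subspace of the finite-dimensional space in question, hence all of it. ∎

Now fix a nonzero $f_0\ge0$ in $C^\infty(\partial M)$, and set
$$\Gamma_0=\{f_0>0\},\qquad \mathcal D=C_c^\infty(\Gamma_0),\qquad M'=M\setminus\operatorname{supp}f_0,\qquad v_0=v_{f_0}.$$
For $f\in\mathcal D$, define $y_f=v_f/v_0$ on $M^\circ$. The maximum principle gives $|y_f|\le\sup_{\Gamma_0}|f/f_0|$.

The function $y_f$ extends continuously to $M'$. Indeed, in coordinates near a boundary point of $M'$, the quotients $v_f/x_n$ and $v_0/x_n$ are continuous, and the second is positive by Hopf's lemma.

**Corollary 3.4 (Localized potentials).** *Let $x\in M'$ and $x'\in M$ be distinct. There is $f\in\mathcal D$ such that $y_f>3/4$ near $x$ and $|y_f|<1/4$ near $x'$.*

*Proof.* Apply Theorem 3.2 on two small coordinate balls, with $v=v_0$ near $x$ and $v=0$ near $x'$. Near both points the errors tend to zero in $C^1$ and vanish on $\partial M$. They are therefore $o(1)\,d$. Since $v_0\ge d/C$, the claim follows. ∎

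Let $Z$ be the set of linear functionals $z$ on $\mathcal D$ satisfying $|z(f)|\le\sup_{\Gamma_0}|f/f_0|$, with the topology of pointwise convergence. As the dual unit ball of a separable normed space, $Z$ is compact and metrizable. It depends only on $\Gamma_0$ and $f_0$. We define a normalized Poisson embedding and the closure of its image by
$$Y:M'\to Z,\qquad Y(x)(f)=y_f(x),\qquad S=\overline{Y(M^\circ)} .$$

**Lemma 3.5.** *The map $Y$ is a homeomorphism of $M'$ onto a relatively open subset of $S$.*

*Proof.* The map is continuous, takes values in $S$, and is injective by Corollary 3.4.

Let $B\subset M'$ be a compact neighborhood of $x$. Every sequence in $M^\circ\setminus B$ has a subsequence converging in $M$ to a point other than $x$. Corollary 3.4 therefore shows that $Y(x)\notin\overline{Y(M^\circ\setminus B)}$. Since
$$S=Y(B)\cup\overline{Y(M^\circ\setminus B)},$$
the set $Y(B)$ is a neighborhood of $Y(x)$ in $S$. Thus $Y$ is open. ∎

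## 4. Identification of the manifold and uniqueness

### 4.1. Identification by a sign test

The next statement does not require the detectors to vanish on $\Gamma$.

**Proposition 4.1.** *Let $h_j\in C^\infty(\partial M_j)$ be nonnegative and nonzero, with harmonic extensions $w_j$. Suppose that*
$$I_1(f,h_1)=I_2(f,h_2)\quad\text{for all }f\in C_c^\infty(\Gamma).$$
*Then there are $\kappa,\Psi,c$ as in Theorem 1.1 that satisfy (i) and (ii), as well as*
$$v_{1,f}=c\,(v_{2,f}\circ\Psi)\quad\text{for all }f\in C_c^\infty(\Gamma), \tag{4.1}$$
$$\Psi^*(q_2w_2\,dV_2)=c^rq_1w_1\,dV_1. \tag{4.2}$$

*Proof.* Fix a nonzero $f_0\ge0$ in $C_c^\infty(\Gamma)$, and form the objects of Section 3.2 for both media. The two embeddings have the same target $Z$.

*Step 1. The closures of the images coincide.*

The measure $\mu_j=v_{j,0}^rw_jq_j\,dV_j$ is finite, and it is positive on every nonempty open set. For $f\in\mathcal D$ and $t\in\mathbb R$,
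$$I_j(f-tf_0,h_j)=\int N(y_{j,f}-t)\,d\mu_j .$$
By Lemma 3.1, the measures $(y_{j,f})_*\mu_j$ agree for $j=1,2$. In particular, the integrals $\int e^{iy_{j,f}}d\mu_j$ agree. By the Stone–Weierstrass theorem, the functions $z\mapsto e^{iz(f)}$ span a dense subspace of $C(Z)$. Hence
$$(Y_1)_*\mu_1=(Y_2)_*\mu_2. \tag{4.3}$$

Test (4.3) with the nonnegative function $\operatorname{dist}(\cdot,S_1)$. The left side is zero, so this function vanishes on $Y_2(M_2^\circ)$. Thus $S_2\subset S_1$, and by symmetry $S_1=S_2$.

*Step 2. Interior points correspond to interior points.*

Let $x\in M_1^\circ$. By Step 1 there are $x_i\in M_2^\circ$ with $Y_2(x_i)\to Y_1(x)$. We may assume that $x_i\to b\in M_2$.

Suppose that $b\in\partial M_2$. Choose a nonzero $f_0^*\ge0$ in $\mathcal D$ whose support misses $b$, and mark the objects built from $f_0^*$ with a star. For $f\in\mathcal D^*$ we have $y_f^*=y_f/y_{f_0^*}$, and $y_{1,f_0^*}(x)>0$. Therefore
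$$Y_1^*(x)=\lim Y_2^*(x_i)=Y_2^*(b).$$
Step 1 also gives $S_1^*=S_2^*$. By Lemma 3.5, some neighborhood of the interior point $x$ is then homeomorphic to a neighborhood of the boundary point $b$, with $x$ mapped to $b$. This contradicts invariance of domain.

Thus $b\in M_2^\circ$ and $Y_1(x)=Y_2(b)$. By symmetry,
$$\Psi=Y_2^{-1}\circ Y_1:M_1^\circ\to M_2^\circ$$
is a homeomorphism. Put $c=v_{1,0}/(v_{2,0}\circ\Psi)$. Then (4.1) holds for $f\in\mathcal D$.

For general $f\in C_c^\infty(\Gamma)$, repeat the construction with a function $\tilde f_0$ that is positive on $\operatorname{supp}f\cup\operatorname{supp}f_0$. The resulting $\tilde\Psi,\tilde c$ satisfy (4.1) for $f$, for $f_0$, and on $\mathcal D$. Taking ratios gives $Y_1=Y_2\circ\tilde\Psi$. Hence $\tilde\Psi=\Psi$ and $\tilde c=c$, which proves (4.1).

By Corollary 3.3, near each point of $M_2^\circ$ some $n$ functions $y_{2,f}$ form coordinates of class $C^1\cap W^{2,p}$. In these coordinates, the components of $\Psi$ are the functions $y_{1,f}$. The same argument applies to $\Psi^{-1}$. Thus $\Psi$ is a $C^1$ diffeomorphism, of class $W^{2,p}_{\rm loc}$ for all $p<\infty$. Finally, (4.3) gives $\Psi^*\mu_2=\mu_1$, which is (4.2).

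*Step 3. The metrics are conformal.*

We use a low-regularity form of the conformality of harmonic morphisms [Fug78]. Put $\tilde g=\Psi^*g_2$. In local coordinates on $M_1^\circ$, define
$$A=v_{1,0}^2\,|g_1|^{1/2}g_1^{-1},\qquad B=(v_{2,0}\circ\Psi)^2\,|\tilde g|^{1/2}\tilde g^{-1}.$$
These matrices are positive definite, continuous and locally in $W^{1,p}$. By (2.1),

- $\operatorname{div}(A\nabla y)=0$ if and only if $v_{1,0}\,y$ is $g_1$-harmonic;
- $\operatorname{div}(B\nabla y)=0$ if and only if $v_{2,0}\,(y\circ\Psi^{-1})$ is $g_2$-harmonic.

Every $y_{1,f}$ solves both equations. By Theorem 3.2, every solution of the first equation in a small ball therefore solves the second.

Fix a point $x$ and a quadratic polynomial $P$ with $\operatorname{tr}(A(x)D^2P)=0$. Solve
$$\operatorname{div}\big(A(x+\delta\,\cdot)\nabla y_\delta\big)=0\ \text{ in the unit ball},\qquad y_\delta=P\ \text{ on the unit sphere}.$$
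As $\delta\to0$, the energy estimate gives $y_\delta\to P$ in $H^1$. Each $y_\delta$ also solves the equation with coefficient $B(x+\delta\,\cdot)$. Passing to the limit yields $\operatorname{tr}(B(x)D^2P)=0$. It follows that $B=\kappa A$ for a positive scalar function $\kappa\in W^{1,p}_{\rm loc}$.

Comparing the two equations now gives $\nabla\kappa\cdot A\nabla y_{1,f}=0$ almost everywhere. Locally, $n$ of these gradients form a basis. Hence $\kappa$ is constant, and
$$|\tilde g|^{1/2}\tilde g^{-1}=\kappa c^2|g_1|^{1/2}g_1^{-1}. \tag{4.4}$$
Since $n\ge3$, this is equivalent to (ii).

The function $1/(v_{2,0}\circ\Psi)$ solves the equation for $B$, hence the equation for $A$. So $c$ is $g_1$-harmonic. Symmetrically, $1/(c\circ\Psi^{-1})$ is $g_2$-harmonic.

*Step 4. Behavior at the boundary.*

Choose nonzero $f,f'\ge0$ in $C_c^\infty(\Gamma)$ with disjoint supports. Hopf's lemma and $C^1$ regularity give $\min(v_{j,f},v_{j,f'})\asymp d_j$ on $M_j$. By (4.1),
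$$d_1\asymp c\,(d_2\circ\Psi). \tag{4.5}$$

By (ii), $\Psi$ multiplies lengths by $\lambda=(\kappa c^2)^{1/(n-2)}$. Harnack's inequality gives $\lambda\asymp\lambda(x)$ on the closed ball of radius $d_1(x)/2$ about $x$. Every curve from $\Psi(x)$ to $\partial M_2$ leaves the image of this ball. Therefore $d_2(\Psi(x))\ge\lambda(x)d_1(x)/C$. The same argument for $\Psi^{-1}$ gives the reverse bound, so
$$d_2\circ\Psi\asymp\lambda\,d_1 .$$
Together with (4.5), this gives $c\lambda\asymp1$, and hence $c\asymp1$.

Thus $\Psi$ is bi-Lipschitz for the length metrics of the interiors. It extends to their completions $M_1$ and $M_2$, and maps boundary onto boundary.

Let $x\in\Gamma$, and let $c_*>0$ be any limiting value of $c$ at $x$. By (4.1), $f(x)=c_*f(\Psi(x))$ for all $f\in C_c^\infty(\Gamma)$. This forces $\Psi(x)=x$ and $c_*=1$, which proves (i). ∎

### 4.2. Disjoint data

We first record how the linear flux transforms.

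**Lemma 4.2.** *Let $\kappa,\Psi,c$ be as in Theorem 1.1 and satisfy (i), (ii) and (4.1). Suppose that $h_2=0$ on $\Gamma$. Then $w'=\kappa c\,(w_2\circ\Psi)$ is $g_1$-harmonic, is $C^1$ up to $\Gamma$, vanishes on $\Gamma$, and satisfies*
$$\ell_2(f,h_2)=\int_\Gamma f\,\partial_\nu w'\,dS_1\quad\text{for all }f\in C_c^\infty(\Gamma).$$

*Proof.* Harmonicity follows from (2.1) and (4.4). The function $w'$ tends to zero on $\Gamma$, so Proposition A.1 gives its regularity there.

Choose $\chi\in C^\infty(M_2)$ with $\chi=1$ on $\operatorname{supp}f$ and $\operatorname{supp}\chi\cap\partial M_2\subset\Gamma$. Write $v_j=v_{j,f}$. For harmonic functions $v$ and $w$, the field $v\nabla w-w\nabla v$ is divergence free. Hence
$$\begin{aligned}
\ell_2(f,h_2)=\int_\Gamma f\,\partial_\nu w_2\,dS_2
&=\int_{M_2}(v_2\,dw_2-w_2\,dv_2)\cdot d\chi\,dV_2\\
&=\int_{M_1}(v_1\,dw'-w'\,dv_1)\cdot d(\chi\circ\Psi)\,dV_1
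=\int_\Gamma f\,\partial_\nu w'\,dS_1 .
\end{aligned}$$
The change of variables uses (4.4) and $v_1\,dw'-w'\,dv_1=\kappa c^2\,\Psi^*(v_2\,dw_2-w_2\,dv_2)$. ∎

*Proof of Theorem 1.1.* Assume (1.2). By (2.3), both $\ell_j(f,h_j)$ and $I_j(f,h_j)$ are independent of $j$. Proposition 4.1 gives (i) and (ii).

Since $\ell_1(f,h_1)=\int_\Gamma f\,\partial_\nu w_1\,dS_1$, Lemma 4.2 shows that $w'-w_1$ has zero Cauchy data on $\Gamma$. Thus $w'=w_1$. Inserting this in (4.2) proves (iii).

Conversely, assume (i)–(iii), and let $f\in C_c^\infty(\Gamma)$. By (2.1), (4.4) and (iii), the function $c\,(u_{2,f}\circ\Psi)$ solves the equation of the first medium in $M_1^\circ$. By (i), it is continuous on $M_1$ with boundary value $f$. Proposition 2.1 gives
$$u_{1,f}=c\,(u_{2,f}\circ\Psi).$$
The same argument with $q_j=0$ gives (4.1), so Lemma 4.2 yields $\ell_1(f,h_1)=\ell_2(f,h_2)$. By (iii),
$$\int_{M_1}q_1N(u_{1,f})w_1\,dV_1=\int_{M_2}q_2N(u_{2,f})w_2\,dV_2 .$$
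Now (1.2) follows from (2.2). ∎

### 4.3. Data on one patch

*Proof of Theorem 1.2.* By (2.3), $\ell_1=\ell_2$ and $I_1=I_2$ on $C_c^\infty(\Gamma)^2$. Apply Proposition 4.1 with a nonzero detector $h_1=h_2\ge0$ in $C_c^\infty(\Gamma)$. Since $c=1$ on $\Gamma$, the function $c$ is $C^1$ up to $\Gamma$.

Let $f\in C_c^\infty(\Gamma)$ and $v=v_{1,f}$. Then
$$c^2|d(v/c)|^2=|dv|^2-\operatorname{div}\big((v^2/c)\nabla c\big).$$
Near $\partial M_1\setminus\Gamma$ we have $|v|\le Cd_1$ and $|dc|\le C/d_1$. The field $(v^2/c)\nabla c$ therefore tends to zero there and has bounded divergence. Integrating, and using (4.1) and (4.4), we obtain
$$\ell_2(f,f)=\kappa\Big(\ell_1(f,f)-\int_\Gamma f^2\,\partial_\nu c\,dS_1\Big).$$
Since $\ell_1=\ell_2$, it follows that
$$(\kappa-1)\,\ell_1(f,f)=\kappa\int_\Gamma f^2\,\partial_\nu c\,dS_1 .$$

By the trace theorem, $\ell_1(f,f)/\|f\|_{L^2}^2$ is unbounded as $f$ ranges over functions supported in a fixed closed ball of $\Gamma$. Hence $\kappa=1$, and then $\partial_\nu c=0$ on $\Gamma$. Unique continuation gives $c\equiv1$, so $\Psi$ is an isometry.

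Finally, (4.1) gives $w_1=w_2\circ\Psi$, and (4.2) gives $q_1=q_2\circ\Psi$. ∎

## 5. Hölder stability with finitely many boundary profiles

Let $\mathcal G$ be the $C^3$ closure of the set of metrics occurring in $\mathcal A_E$. It is compact. We begin with a uniform harmonic embedding, in the spirit of Greene and Wu [GW75].

**Lemma 5.1.** *There are $f_1,\dots,f_L\in C^\infty(\partial M)$ and $C>0$ such that, for every $g\in\mathcal G$, the map $X=(v_{f_1},\dots,v_{f_L})$ has the following properties.*

*(a) $|X(x)-X(x')|\ge\operatorname{dist}_{g_0}(x,x')/C$ for all $x,x'\in M$.*

*(b) For every $x\in M$ and every $g$-trace-free symmetric form $Q$ at $x$, there is $a\in\mathbb R^L$ such that $|a|\le C|Q|$, $d(a\cdot X)(x)=0$ and $\nabla^2(a\cdot X)(x)=Q$.*

*Proof.* First fix $g$, and extend it to a larger compact manifold containing $M$ in its interior. By Corollary 3.3, at each point of $M$ the pairs $(dv,\nabla^2v)$ of harmonic functions on the larger manifold span the space
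$$\{(\xi,Q):\operatorname{tr}_gQ=0\}.$$
By compactness, finitely many functions achieve this at all points. They define an immersion, and so they separate nearby points. By Theorem 3.2, finitely many further functions separate the remaining pairs.

By the Schauder estimates, spanning and injectivity persist under small $C^{2,\alpha}$ changes of the boundary values and small $C^3$ changes of $g$. We may therefore take smooth boundary values that work on a neighborhood of $g$.

Both properties also persist when functions are added. A finite cover of $\mathcal G$ thus gives one family that works for all $g\in\mathcal G$. Compactness of $\mathcal G\times M$ makes the constants uniform. ∎

*Proof of Theorem 1.3.* Put $V=\operatorname{span}\{1,f_1,\dots,f_L\}$, and number the functions so that $f_1$ is not constant. Let $X_j$ be the map of Lemma 5.1 for $g_j$. These maps are uniformly bounded in $C^4$, and $X_1=X_2$ on $\partial M$.

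We may assume that $\varepsilon$ is small, since otherwise $\Psi=\mathrm{Id}$ works. The symbol $\eta$ stands for a bound $C\varepsilon^\theta$, whose constants $C,\theta>0$ may change from line to line.

*Step 1. Comparison of measures.*

Let $f,h$ lie in the unit ball of $V$, and let $0<t\le1$. Since $\ell_j(f,1)=0$, Proposition 2.2 gives
$$|I_1(f,1)-I_2(f,1)|\le\varepsilon t^{-r}+Ct^{r-1},\qquad |\ell_1(f,h)-\ell_2(f,h)|\le\varepsilon t^{-1}+Ct^{r-1}.$$
Choose $t=\varepsilon^{1/(2r-1)}$. By homogeneity,
$$|I_1(f,1)-I_2(f,1)|\le\eta\|f\|_\infty^r\quad(f\in V),\qquad |\ell_1(f_1,f_1)-\ell_2(f_1,f_1)|\le\eta. \tag{5.1}$$

Set $\mu_j=q_j\,dV_j$ and $m=(X_1)_*\mu_1-(X_2)_*\mu_2$. For a unit vector $\omega\in\mathbb R^L$, apply (5.1) to $\sum_i\omega_if_i-t$ with $t\in\mathbb R$. Lemma 3.1 then applies to the projection of $m$ in the direction $\omega$. Hence
$$|\widehat m(\xi)|\le C\delta+\eta\,\delta^{-k}(1+|\xi|)^k\quad\text{for all }\xi\in\mathbb R^L,\ 0<\delta\le1 .$$

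Let $\|\varphi\|_{W^{1,\infty}(\mathbb R^L)}\le1$. Cut $\varphi$ off outside a fixed ball containing $\operatorname{supp}m$, and mollify it at scale $s\le1$. Fourier inversion gives
$$\Big|\int\varphi\,dm\Big|\le Cs+C\delta s^{-L}+\eta\,\delta^{-k}s^{-k-L}.$$
Take $\delta=s^{L+1}$, and take $s$ to be a sufficiently small power of $\varepsilon$. We conclude that
$$\Big|\int\varphi(X_1)\,d\mu_1-\int\varphi(X_2)\,d\mu_2\Big|\le\eta\,\|\varphi\|_{W^{1,\infty}}. \tag{5.2}$$

*Step 2. The sign test and the diffeomorphism.*

Use $\varphi=\min\{1,\operatorname{dist}(\cdot,X_2(M))\}$ in (5.2). The function $\varphi\circ X_1$ is nonnegative and uniformly Lipschitz, and its $\mu_1$-integral is at most $\eta$. Since $q_1\ge1/E$, this integral is at least $(\max\varphi\circ X_1)^{n+1}/C$. Thus $X_1(M)$ lies within distance $\eta$ of $X_2(M)$.

Attach a thin open collar to $M$, obtaining $\widetilde M$, and extend $X_2$ with a uniform $C^4$ bound. By Lemma 5.1(a), the collar can be chosen independently of $g_2$ so that the extension is uniformly bi-Lipschitz. The nearest point projection $\pi$ onto $X_2(\widetilde M)$ is then defined, and uniformly $C^3$, within a fixed distance of $X_2(M)$. Set
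$$\Psi=X_2^{-1}\circ\pi\circ X_1:M\to\widetilde M .$$
The difference $X_1-X_2\circ\Psi$ is at most $\eta$ in $C^0$ and is bounded in $C^3$. By interpolation,
$$\|X_1-X_2\circ\Psi\|_{C^2}\le\eta. \tag{5.3}$$

By (5.3) and Lemma 5.1(a), $\Psi$ is a uniformly bi-Lipschitz $C^3$ embedding. It is the identity on $\partial M$, because $X_1=X_2$ there.

The connected set $\Psi(M^\circ)$ is open and relatively closed in $\widetilde M\setminus\partial M$, so it is a component. It has compact closure in $\widetilde M$, while the collar components do not. Hence $\Psi(M)=M$.

*Step 3. The metric.*

The metric $\tilde g=\Psi^*g_2$ is uniformly positive and bounded in $C^2$. The map $X_2\circ\Psi$ is $\tilde g$-harmonic, so (5.3) gives
$$|\Delta_{\tilde g}X_1|\le\eta. \tag{5.4}$$
By Lemma 5.1(b), $|\operatorname{tr}_{\tilde g}Q|\le\eta|Q|$ for every $g_1$-trace-free $Q$. Put $\lambda=\frac1n\operatorname{tr}(g_1\tilde g^{-1})$, so that $\lambda\asymp1$. Then $\tilde g^{-1}-\lambda g_1^{-1}$ is at most $\eta$ in $C^0$. By interpolation, the same holds in $C^1$.

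We may therefore replace $\tilde g$ by $g_1/\lambda$ in (5.4). Since
$$\Delta_{g_1/\lambda}X_1=\lambda\Delta_{g_1}X_1-\tfrac{n-2}{2}\,d\lambda\cdot dX_1=-\tfrac{n-2}{2}\,d\lambda\cdot dX_1 ,$$
Lemma 5.1(a) gives $|d\lambda|\le\eta$. Thus $\|\tilde g-g_1/\lambda_0\|_{C^0}\le\eta$ for a constant $\lambda_0\asymp1$.

Together with (5.3), this yields
$$\big|\ell_2(f_1,f_1)-\lambda_0^{1-n/2}\,\ell_1(f_1,f_1)\big|\le\eta .$$
As $f_1$ is not constant, $\ell_1(f_1,f_1)\ge1/C$. Now (5.1) gives $|\lambda_0-1|\le\eta$. Hence $\|\Psi^*g_2-g_1\|_{C^0}\le\eta$.

*Step 4. The coefficient.*

Write $\mu_1-\Psi^*\mu_2=a\,dV_1$. The function $a$ is uniformly bounded and Lipschitz. By Lemma 5.1(a), $a\circ X_1^{-1}$ extends to a function $\varphi$ with $\|\varphi\|_{W^{1,\infty}(\mathbb R^L)}\le C$. Using (5.3) and then (5.2), we get
$$\int a^2\,dV_1\le\int\varphi(X_1)\,d\mu_1-\int\varphi(X_2)\,d\mu_2+\eta\le\eta .$$
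The Lipschitz bound upgrades this to $\|a\|_{C^0}\le\eta$. By Step 3, the densities $\Psi^*dV_2$ and $dV_1$ differ by at most $\eta$. Therefore $\|q_2\circ\Psi-q_1\|_{C^0}\le\eta$. ∎

## Appendix A. Elliptic estimates

The following facts are obtained in charts from [GT01, Chapters 6, 8 and 9].

**Proposition A.1.** *Let $g$ be Lipschitz and let $2\le p<\infty$.*

*(a) If $F\in L^p(M)$ and $f$ is smooth, the $H^1$ solution of $-\Delta_gu=F$, $u|_{\partial M}=f$, lies in $W^{2,p}(M)$. When $f=0$, it satisfies $\|u\|_{W^{2,p}}\le C\|F\|_{L^p}$.*

*(b) Let $v$ be harmonic in the interior of a coordinate ball. In the case of a half-ball, assume that $v$ is continuous up to the flat part and constant there. Then the $W^{2,p}$ norm of $v$ on a smaller concentric ball is bounded by a multiple of its $L^2$ norm on the original ball. In particular, $|dv|\le C\|v\|_\infty/d$ for bounded harmonic functions on $M^\circ$.*

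*(c) Let $g\in C^k$, $k\ge2$ and $0<\alpha<1$. Then (a) and (b) hold with $C^{k,\alpha}$ in place of $W^{2,p}$, and with $F\in C^{k-2,\alpha}$.*

*The constants depend on $g$ only through its ellipticity and the corresponding norm.*

## Appendix B. The maximum principle and unique continuation

**Proposition B.1.** *Let $g$ be Lipschitz.*

*(a) If $f\ge0$ is smooth and nonzero, then $v_f>0$ in $M^\circ$, and its inward normal derivative is positive wherever $f=0$. Consequently $v_f\ge d/C$ on $M$.*

*(b) A positive harmonic function $v$ on $M^\circ$ satisfies $v\asymp v(x)$ on the ball of radius $d(x)/2$ about $x$. The constant is independent of $v$ and $x$.*

*(c) A harmonic function on a connected open set vanishes identically if it vanishes on a nonempty open subset. The same holds if it is locally $H^2$ up to a nonempty open piece of $\partial M$ and has zero Cauchy data there.*

Parts (a) and (b) are the strong maximum principle, Hopf's lemma and Harnack's inequality [GT01, Chapters 3, 8 and 9]. The first statement in (c) is due to Aronszajn, Krzywicki and Szarski [AKS62]. The second follows from it by extending the metric across the boundary and extending the function by zero.
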